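\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[textwidth=15cm,textheight=22cm]{geometry}

\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Rbar}{\bar{\mathbb{R}}}
\newcommand{\Ran}{\mathbb{R}_{\mathrm{an}}}
\newcommand{\Ranexp}{\mathbb{R}_{\mathrm{an},\exp}}
\newcommand{\Rab}{\mathbb{R}_{\mathrm{ab}}}
\newcommand{\Rexp}{\mathbb{R}_{\exp}}
\newcommand{\PR}{\mathrm{PR}}
\newcommand{\ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\subs}{\subseteq}
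\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title[Interdefinability of abelian functions]{Interdefinability of abelian functions and reducts of the real exponential field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which exponential maps of commutative algebraic groups are locally definable from which others. More generally, we classify all the structures between the real field and its expansion by these restricted maps and real exponentiation. The method, a descent for closed differential forms, also proves the conjecture of van den Dries and Miller that no structure lies strictly between $\Ran^{\R}$ and $\Ranexp$.
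\end{abstract}

\maketitle

\section{Introduction}

Bianconi \cite{Bia97} deduced from Ax's theorem \cite{Ax71} that no arc of the sine function is definable in $\Rexp$, and later proved a similar result for power functions \cite{Bia05}. Jones, Kirby and Servi \cite{JKS} solved the corresponding problem for elliptic functions. They showed that a Weierstrass $\wp$-function is locally definable from others and complex exponentiation exactly when it comes from one of them by isogeny and Schwarz reflection. Since then McCulloch \cite{McC} has treated restrictions of a $\wp$-function to a real interval, and Jaoui and Kirby \cite{JK} have found Galois-theoretic obstructions to definability from restricted complex exponentiation.

Two questions suggest themselves. What happens for abelian varieties, or for arbitrary commutative algebraic groups? And if $X$ and $Y$ are \emph{any} two sets definable from such functions, when is $X$ definable from $Y$? We answer both.

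Throughout, \emph{definable} means definable with real parameters, and a \emph{structure} is an o-minimal expansion of the real field $\Rbar$. Structures are compared by their definable sets, and reducts are understood to expand $\Rbar$. A \emph{group} is a connected commutative algebraic group over $\R$. Complex groups are included by Weil restriction.

For a set $\cG$ of groups, let $\R_\cG$ be the smallest structure in which the maps $\exp_G:\Lie G\to G(\R)$, for $G\in\cG$, are locally definable, that is, definable near each point. Let $\gen\cG$ be the class of \emph{subquotients} (quotients of connected subgroups) of finite products of members of $\cG\cup\{\ga\}$.

\begin{theorem}\label{exp theorem}
Let $\cG$ be a set of groups and $H$ a group. Then $\exp_H$ is locally definable in $\R_\cG$ if and only if $H\in\gen\cG$.
\end{theorem}

The main theorem of \cite{JKS} is the case of complex elliptic curves and $\C^\times$. For those groups it is also shown in \cite{JKS} that a set definable from each of two unrelated families is semialgebraic. For overlapping families there is a result for holomorphic functions, valid almost everywhere. All these restrictions can be removed.

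\begin{theorem}\label{intersection theorem}
Let $\cG_1$ and $\cG_2$ be sets of groups. A subset of $\R^n$ is definable both in $\R_{\cG_1}$ and in $\R_{\cG_2}$ if and only if it is definable in $\R_{\gen{\cG_1}\cap\gen{\cG_2}}$.
\end{theorem}

Write $\Rab$ for $\R_\cG$ when $\cG$ consists of all groups. Not every reduct of $\Rab$ is generated by exponential maps, as restricted power functions show. The right generators are local Lie subgroups. A \emph{pair} $(G,V)$ is a group $G$ with a linear subspace $V\subs\Lie G$. It is \emph{definable} in a structure if $\exp_G(O)$ is definable for some bounded neighbourhood $O$ of $0$ in $V$. For instance, the pairs
\[\Gamma_G=(\Lie G\times G,\ \text{the diagonal})\quad\text{and}\quad P_\alpha=(\gm^2,\ \R\cdot(1,\alpha))\]
give the graphs of $\exp_G$ near $0$ and of $x^\alpha$ near $1$. If $J$ is a connected algebraic subgroup of $H\times G$, put
\[J[V]=\{w\in\Lie H : (w,v)\in\Lie J\text{ for some }v\in V\}.\]
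A class of pairs is \emph{closed} if it is stable under finite products (including the empty one) and under passing from $(G,V)$ to $(H,J[V])$.

Let $\R(\Pi)$ be the smallest structure in which all pairs from a class $\Pi$ are definable. For a subfield $k\subs\R$, let $\cS^k$ be the expansion of $\cS$ by the functions $x^\alpha$ on $(0,\infty)$ with $\alpha\in k$. We also allow a largest value $k=\infty$, and put $\cS^\infty=(\cS,\exp)$, with unrestricted real exponentiation. Call $(\Sigma,k)$ \emph{admissible} if $\Sigma$ is a closed class which contains $P_\alpha$ for all $\alpha\in k$ when $k$ is a field, and contains $\Gamma_{\gm}$ when $k=\infty$. Our main result is the following.

\begin{theorem}\label{classification}
The map $(\Sigma,k)\mapsto\R(\Sigma)^k$ is an isomorphism from the admissible $(\Sigma,k)$, ordered componentwise by inclusion, onto the lattice of all reducts of $(\Rab,\exp)$. The pairs definable in $\R(\Sigma)^k$ are exactly those in $\Sigma$.
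\end{theorem}

In particular every set definable in $\Rab$ is interdefinable with a single local Lie subgroup, and relative definability of these subgroups is a question about algebraic subgroups and linear algebra. To our knowledge the classification is new even for $\Rexp$, where it can be made explicit.

\begin{cor}\label{Rexp cor}
The reducts of $\Rexp$ are the following, and no two of them coincide:
\begin{enumerate}[(i)]
\item $(\Rbar,(x^\alpha)_{\alpha\in k},(x^\beta|_{[1,2]})_{\beta\in k'})$, for subfields $k\subs k'\subs\R$;
\item $(\Rbar,(x^\alpha)_{\alpha\in k},\exp|_{[0,1]})$, for subfields $k\subs\R$;
\item $\Rexp$ itself.
\end{enumerate}
\end{cor}

Like Wilkie \cite{Wil08} and the authors of \cite{JKS}, we study definability through derivations. We work at generic points of an elementary extension, which is what gives global conclusions, and we do not use a predimension. Theorem~\ref{exp theorem} comes from Ax's argument with invariant forms \cite{Ax72}, as developed by Kirby \cite{Kir09}. The main new step is a descent. A definition of a function $f$ involves auxiliary functions on which some invariant forms vanish. We show that the auxiliary functions can be replaced by semialgebraic functions of the variables, $f$ and its derivatives. The local subgroup they generate is then definable from $f$, and in turn it recovers $f$. The idea of descending closed forms goes back to the theory of integration in finite terms, in particular to Risch \cite{Ris76} and Prelle and Singer \cite{PS83}.

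The descent works over any base structure, and in the last section we use this to prove a further theorem.

\begin{theorem}\label{vdDM}
Let $\cB$ be a polynomially bounded structure which defines $\exp|_{[0,1]}$. Every structure between $\cB$ and $(\cB,\exp)$ is either $(\cB,\exp)$ or $\cB^k$ for a subfield $k$ of $\R$. In particular, no structure lies strictly between $\Ran^{\R}$ and $\Ranexp$.
\end{theorem}

The last statement was conjectured by van den Dries and Miller \cite[2.5(6)]{vdDM96}. It was proved for functions of one variable by Soufflet \cite{Sou02} and by F.-V. and S.~Kuhlmann \cite{KK03}; see also \cite{Ran14}. Jones and Le Gal \cite{JLG} proved the analogue for structures between $\cB$ and $\cB^{\R}$, and the one-variable form of Theorem~\ref{vdDM}.

\section{Local subgroups}

We use the basic theory of o-minimal structures \cite{vdD98} freely. Groups are written additively, and $G(\R)$ is regarded as a Nash submanifold of some $\R^N$. We identify linear forms on $\Lie G$ with invariant $1$-forms on $G$. These forms are closed. Those which vanish on $V$ make up the space $V^\perp$.

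\begin{defn}
Let $O$ be a bounded open neighbourhood of $0$ in $\Lie G$ on which $\exp_G$ is injective. Let $U\subs\exp_G(O)$ be a semialgebraic open neighbourhood of $0$, and let $\log_G:U\to O$ be the inverse of $\exp_G$. We call $\Lambda=\{g\in U:\log_G g\in V\}$ a \emph{plaque} of $(G,V)$.
\end{defn}

A product of plaques is a plaque. On $U$ we have $\omega=d(\omega\circ\log_G)$ for every invariant form $\omega$, so the constant rank theorem gives the following.

\begin{lemma}\label{rank}
Let $Y\subs\R^m$ be open and $F:Y\to G(\R)$ be $C^1$. Suppose the forms $F^*\omega$, for $\omega\in V^\perp$, span a space of dimension $r$ at every point. Then the preimage of any translate of a plaque of $(G,V)$ is empty or a $C^1$ submanifold of dimension $m-r$. Its tangent spaces are the common kernels of these forms.
\end{lemma}

Write $\Sigma(\cS)$ for the class of pairs definable in $\cS$.

\begin{lemma}\label{basic}
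Let $\cS$ be a structure.
\begin{enumerate}[(i)]
\item A pair is definable in $\cS$ if and only if all its plaques are.
\item The class $\Sigma(\cS)$ is closed.
\item The map $\exp_G$ is locally definable if and only if it is definable on some non-empty open set, if and only if $\Gamma_G\in\Sigma(\cS)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A plaque is the image of a bounded neighbourhood of $0$ in $V$. Conversely, suppose $\exp_G(O')$ is definable for such a neighbourhood $O'$, and let $\Lambda\subs U$ be a plaque. For a large enough number of summands, the definable set $Y=U\cap\exp_G(O'+\dots+O')$ contains $\Lambda$. As $\ker\exp_G$ is discrete, $\log_G Y$ meets only finitely many cosets of $V$. So $\Lambda$ is a union of connected components of $Y$, and is definable.

(ii) Products are clear. Given $J\subs H\times G$ and a definable plaque $\Lambda$ of $(G,V)$, take a small semialgebraic neighbourhood $U'$ of $0$ in $J(\R)$. The set $\{(h,g)\in U':g\in\Lambda\}$ is the exponential of a bounded neighbourhood of $0$ in $\Lie J\cap(\Lie H\times V)$. Its projection to $H$ shows that $(H,J[V])$ is definable.

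(iii) Use $\exp_G(x)=N\cdot(\exp_G(v+x/N)-\exp_G(v))$ with $N$ large.
\end{proof}

Thus $\R(\Pi)$ is the expansion of $\Rbar$ by one plaque for each member of $\Pi$. It is a reduct of $\Ran$, and $\R_\cG=\R(\{\Gamma_G:G\in\cG\})$.

\begin{fact}[Gabrielov \cite{Gab96}]\label{Gabrielov}
Take a family of real functions, each analytic near a closed cube, which is closed under partial differentiation. The expansion of $\Rbar$ by their restrictions to the cubes, extended by zero, is model complete.
\end{fact}

\begin{lemma}\label{existential}
Every set definable in $\R(\Pi)$ is a finite union of coordinate projections of sets $\{e\in Z:F(e)\in\Lambda\}$, where $\Lambda$ is a plaque of a finite product $(G,V)$ of members of $\Pi$, and $Z$ and $F:Z\to G(\R)$ are semialgebraic.
\end{lemma}
\begin{proof}
For each $(G,V)\in\Pi$, choose a Nash chart at $0$ in which some plaque is the graph of an analytic map $\psi$ defined near the closed unit cube. The tangent spaces of the plaque are the translates of $V$. So, if the chart is small enough, the first partial derivatives of $\psi$ are Nash functions of $(u,\psi(u))$, and then so are all the higher ones. Apply Fact~\ref{Gabrielov} to the components of all the $\psi$ and their derivatives. The resulting structure is $\R(\Pi)$.

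After adding variables for subterms, an existential formula defines a projection of a positive Boolean combination of semialgebraic conditions and conditions saying that $(u,w)$ lies on the graph of some $\psi$. Put this in disjunctive normal form, and in each disjunct take the product of the plaques which occur.
\end{proof}

\section{The definable closure}

Let $\cM$ be a structure and $\UU$ a sufficiently saturated elementary extension. Definable sets are still those defined over $\R$, and we use the same letters for their interpretations in $\UU$. For each reduct $\cS$ of $\cM$, the definable closure $\dcl_\cS$ over $\R$ is a pregeometry on $\UU$.

A tuple is \emph{$\cS$-generic} if it is $\dcl_\cS$-independent. An $\cS$-definable condition which holds at such a tuple holds on an $\cS$-definable open cell containing it. In particular, for each $r$, an $\cS$-definable function is $C^r$ on such a cell.

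The next lemma is a standard kind of reduction; compare \cite[Section~2]{JLG}.

\begin{lemma}\label{compactness}
Let $\cS'\subs\cS\subs\cM$. If $\dcl_{\cS}(a)=\dcl_{\cS'}(a)$ for all finite $\cM$-generic tuples $a$, then $\cS=\cS'$.
\end{lemma}
\begin{proof}
We show by induction on $n$ that $\cS$-definable subsets of $\R^n$ and functions on $\R^n$ are $\cS'$-definable. The case $n=0$ is trivial. For subsets, the inductive step is cell decomposition.

Now let $f:\R^n\to\R$ be $\cS$-definable. By hypothesis and saturation there are $\cS'$-definable functions $g_1,\dots,g_r$ such that the set $Y$ where $f$ differs from every $g_i$ has empty interior. The sets $\{f=g_i\}$ are $\cS'$-definable, being $\cS$-definable subsets of $\R^n$. So are the cells of a decomposition of $Y$. Each of these cells maps injectively to $\R^{n-1}$ under a coordinate projection, so on each of them $f$ is $\cS'$-definable by induction.
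\end{proof}

\begin{fact}[Miller \cite{Mil94b,Mil94a}]\label{dichotomy}
If $\cS$ does not define $\exp$, then it is polynomially bounded, and the $\alpha$ for which $x^\alpha$ is definable form a field $k(\cS)$. Every definable function of one variable is then ultimately zero or asymptotic at $+\infty$ to $cx^\alpha$, with $c\ne0$ and $\alpha\in k(\cS)$. For each subfield $k\subs\R$ we have $k(\Ran^k)=k$.
\end{fact}

If $\cS$ defines $\exp$, we put $k(\cS)=\infty$.

\begin{fact}\label{terms}
Let $\cB$ be a polynomially bounded structure.
\begin{enumerate}[(i)]
\item Suppose $\cB$ defines $\exp|_{[0,1]}$. Then $\cM=(\cB,\exp)$ is o-minimal, and a $\dcl_\cB$-closed subset of $\UU$ which is closed under $\exp$ and $\log$ is $\dcl_\cM$-closed.
\item Suppose $\cB\subs\Ran$ defines $x^\alpha|_{[1,2]}$ for all $\alpha$ in a field $k$, and let $\cM=\cB^k$. A $\dcl_\cB$-closed subset of $\UU$ which is closed under powers with exponents in $k$ is $\dcl_\cM$-closed.
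\end{enumerate}
\end{fact}
\begin{proof}
Part (i) follows from the quantifier elimination and universal axiomatization in \cite[Theorem~B]{vdDS00}. Part (ii) is due to Miller \cite{Mil94a,MilUp}. Since the published paper treats $\cB=\Ran$, we recall the argument.

Call a small subfield \emph{good} if it is $\dcl_\cB$-closed and closed under powers. By an \emph{embedding} of it we mean a $\cB$-elementary map to $\UU$ which commutes with powers. Let $v$ be the natural valuation. Suppose $K$ is small and $\dcl_\cB$-closed, and $\Theta\subs K^{>0}$ is a subgroup closed under powers with $v\Theta=vK$. Each positive element of $K$ is $r\theta u$ with $r\in\R$, $\theta\in\Theta$ and $u\in[1,2]$. So $K$ is good, and a $\cB$-elementary map on $K$ which commutes with powers on $\Theta$ is an embedding.

Let $\phi$ be an embedding of a good field $K$, let $x\notin K$, and let $x'$ realize the image of the cut of $x$. Extend $\phi$ to $K_1=\dcl_\cB(Kx)$ by $x\mapsto x'$. If $vK_1=vK$, this is an embedding of a good field. Otherwise take $y\in K_1^{>0}$ with $vy\notin vK$, and a well-ordered $\Q$-basis $(\alpha_i)$ of $k$ starting with $1$. Adjoin the $y^{\alpha_i}$ one at a time, closing under $\dcl_\cB$. By the valuation inequality \cite[Section~5]{vdD97}, each step raises the $\Q$-dimension of the value group by at most one. As $vK$ is a $k$-vector space, the step therefore adds exactly the new summand $\Q\alpha_i\,vy$. So the cut of $y^{\alpha_i}$ over the preceding field is determined by comparisons with elements $cy^\beta$, where $c\in K^{>0}$ and $\beta\in k\smallsetminus\{\alpha_i\}$, and hence by the cut of $y$ over $K$. The same holds for $\phi(y)$. Thus $\phi$ extends by $y^{\alpha_i}\mapsto\phi(y)^{\alpha_i}$. Taking $\Theta=K^{>0}y^k$, we again have an embedding of a good field containing $x$.

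By back and forth, embeddings are $\cM$-elementary. Taking $\phi$ to be the identity, we see that all realizations of the cut of $x$ have the same type over $K$. So $x\notin\dcl_\cM(K)$.
\end{proof}

\section{Derivations}

Fix structures $\cB\subs\cM$ and an $\cM$-generic tuple $a=(a_1,\dots,a_n)$. Put $K=\dcl_\cM(a)$, an elementary substructure of $\UU$. Each element of $K$ is $f(a)$ for some $\cM$-definable $f$, and two such functions with the same value agree on an open cell containing $a$. So
\[\partial_i f(a)=\frac{\partial f}{\partial x_i}(a)\]
defines commuting derivations $\partial_1,\dots,\partial_n$ of $K$. Their common field of constants is $\R$, because a function with zero gradient on a cell is constant.

Let $\Omega$ be the $K$-vector space generated by symbols $db$, for $b\in K$, subject to
\[d(F(c))=\sum_j\frac{\partial F}{\partial x_j}(c)\,dc_j\]
whenever $F$ is a $\cB$-definable $C^1$ function on an open set containing the tuple $c$. By the chain rule, each $\partial_i$ induces a $K$-linear map $\eta\mapsto\eta(\partial_i)$ from $\Omega$ to $K$ with $db(\partial_i)=\partial_ib$.

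Let $(z_j)$ be a $\dcl_\cB$-basis of $K$. Each $b\in K$ is a $\cB$-definable function of finitely many $z_j$, and differentiating this function defines elements $D_jb\in K$. The $D_j$ commute and obey the chain rule, and $db=\sum_jD_jb\,dz_j$. It follows that the $dz_j$ form a basis of $\Omega$, with coordinate functions induced by the $D_j$. Any independent set extends to a basis, so
\begin{equation}\label{dcl span}
b\in\dcl_\cB(c_1,\dots,c_r)\iff db\in K\,dc_1+\dots+K\,dc_r.
\end{equation}
When $\cB=\Rbar$ the bases are the transcendence bases, and $\Omega$ is the space of K\"ahler differentials of $K$ over $\R$.

Call $\eta\in\Omega$ \emph{closed} if, for every basis, its expression $\sum_jp_j\,dz_j$ satisfies $D_lp_j=D_jp_l$ for all $j,l$. Each $db$ is closed.

\begin{lemma}\label{Lie derivative}
There are additive maps $\nabla_i:\Omega\to\Omega$ such that $\nabla_i(c\eta)=(\partial_ic)\eta+c\nabla_i\eta$ for all $c$ and $\eta$, and $\nabla_i\eta=d(\eta(\partial_i))$ when $\eta$ is closed.
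\end{lemma}
\begin{proof}
Fix a basis. For $\eta=\sum_jp_j\,dz_j$ put $\nabla_i\eta=\sum_j(\partial_ip_j\,dz_j+p_j\,d\partial_iz_j)$. The first property is clear, and
\[\nabla_i\eta-d(\eta(\partial_i))=\sum_j\partial_ip_j\,dz_j-\sum_l\partial_iz_l\,dp_l=\sum_{j,l}(D_lp_j-D_jp_l)\,\partial_iz_l\,dz_j.\qedhere\]
\end{proof}

We also need the classical Wronskian criterion in several variables.

\begin{lemma}\label{Wronskian}
If $c_1,\dots,c_r\in K$ are linearly independent over $\R$, then the vectors $(\partial^\nu c_1,\dots,\partial^\nu c_r)$, for $\nu\in\mathbb{N}^n$, span $K^r$.
\end{lemma}
\begin{proof}
The space of $x\in K^r$ with $\sum_lx_l\partial^\nu c_l=0$ for all $\nu$ is stable under the $\partial_i$. Suppose it is non-zero, and take a non-zero $x$ in it with minimal support and some entry equal to $1$. Each $\partial_ix$ has smaller support, so is zero. Then $x\in\R^r$ and $\sum_lx_lc_l=0$, a contradiction.
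\end{proof}

\section{Invariant forms}

We keep the notation of the previous section. An invariant form $\omega$ on a group $G$ can be written on $G(\R)\subs\R^N$ as $\sum_lq_l\,dy_l$ with Nash coefficients. For $\gamma\in G(K)$ put
\[\gamma^*\omega=\sum_lq_l(\gamma)\,d\gamma_l\in\Omega.\]
If $\gamma=F(z)$ with $F$ a $\cB$-definable map and $z$ a $\cB$-generic tuple, then $\gamma^*\omega$ is the value at $z$ of the usual pullback $F^*\omega$. Hence $\gamma^*\omega$ is closed. If $\gamma=h(a)$ with $h$ an $\cM$-definable map, then $\gamma^*\omega$ vanishes on all the $\partial_i$ exactly when $h^*\omega=0$ on an open cell containing $a$.

\begin{defn}
A point $\gamma\in G(K)$ is \emph{tangent to $V$} if $(\gamma^*\omega)(\partial_i)=0$ for all $i$ and all $\omega\in V^\perp$. For a class $\Pi$ of pairs, a \emph{$\Pi$-form} is an element $\gamma^*\omega$, where $(G,V)$ is a finite product of members of $\Pi$, the point $\gamma$ is tangent to $V$, and $\omega\in V^\perp$.

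We say that \emph{$\Pi$ controls $\cM$ over $\cB$} if, for every $\cM$-generic tuple $a$, the space $\Omega$ is spanned by the $da_i$ and the $\Pi$-forms.
\end{defn}

Points of a plaque are tangent to $V$. By taking products, we can write any finitely many $\Pi$-forms with the same $G$, $V$ and $\gamma$. So the $\Pi$-forms make up an $\R$-vector space. By Lemma~\ref{Lie derivative} they are killed by every $\nabla_i$.

If $\Pi$ controls $\cM$ over $\cB$, then any $\eta$ which vanishes on all the $\partial_i$ is a $K$-linear combination of $\Pi$-forms alone. Indeed, evaluating at $\partial_i$ shows that the coefficient of $da_i$ is zero.

The next proposition takes the place of the implicit definitions used in \cite{JW08,JKS,McC}.

\begin{prop}\label{control}\
\begin{enumerate}[(i)]
\item Any class $\Pi$ controls $\R(\Pi)$ over $\Rbar$. If $(\Pi,k)$ is admissible, then $\Pi$ controls $\R(\Pi)^k$ over $\Rbar$.
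\item If $\cB$ is polynomially bounded and defines $\exp|_{[0,1]}$, then $\{\Gamma_{\gm}\}$ controls $(\cB,\exp)$ over $\cB$.
\end{enumerate}
\end{prop}
\begin{proof}
In (ii) put $\Pi=\{\Gamma_{\gm}\}$. In each case let $K_0$ be the set of $b\in K$ such that $db$ lies in the span of the $da_i$ and the $\Pi$-forms. We must show that $K_0=K$. Certainly $K_0$ contains $a$ and is definably closed in the base structure.

If we have adjoined $\exp$, then $d(e^c)/e^c-dc$ is a $\Pi$-form for each $c\in K$, so $K_0$ is closed under $\exp$ and $\log$. If we have adjoined $x^\alpha$, then $d(c^\alpha)/c^\alpha-\alpha\,dc/c$ is a $\Pi$-form for each $c>0$, so $K_0$ is closed under $x^\alpha$. By Fact~\ref{terms} this proves (ii), and for (i) it remains to show that $K_0$ is definably closed in $\R(\Pi)$.

So let $b=f(c)$, with $c$ a tuple from $K_0$ and $f$ definable in $\R(\Pi)$. We may assume that $c$ is $\R(\Pi)$-generic, and that $f$ is $C^1$ with domain an open cell. By Lemma~\ref{existential} there is a set $\{e\in Z:F(e)\in\Lambda\}$ which projects into the graph of $f$ and has a point $e$ over $K$ projecting to $(c,b)$. Here $\Lambda$ is a plaque of a product $(G,V)$ of members of $\Pi$. The point $\gamma=F(e)$ is tangent to $V$.

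Let $y$ be a transcendence basis of $\R(e)$ over $\R$. Write $e=\phi(y)$, where $\phi:Y\to Z$ is semialgebraic and $Y$ is an open cell containing $y$. After shrinking $Y$, the maps $\phi$ and $\Phi=F\circ\phi$ are $C^1$, and the forms $\Phi^*\omega$, for $\omega\in V^\perp$, span a space of constant dimension. Let $\phi'$ and $\phi''$ be the components of $\phi$ giving $c$ and $b$. On $\Phi^{-1}(\Lambda)$ we have $\phi''=f\circ\phi'$. By Lemma~\ref{rank}, at each real point of $\Phi^{-1}(\Lambda)$ the covector
\[d\phi''-\sum_j\frac{\partial f}{\partial x_j}(\phi')\,d\phi'_j\]
vanishes on the common kernel of the $\Phi^*\omega$, and so is a linear combination of them. This is a first-order statement, so it holds at $y$. Thus $db-\sum_j\frac{\partial f}{\partial x_j}(c)\,dc_j$ is a $K$-linear combination of the $\Pi$-forms $\gamma^*\omega$, and $b\in K_0$.
\end{proof}

\section{Definability of exponential maps}

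\subsection*{Definable pairs}

\begin{prop}\label{pairs}
Suppose $\Pi$ controls $\cM$ over $\Rbar$. Then every pair definable in $\cM$ has the form $(H,J[V])$, where $(G,V)$ is a finite product of members of $\Pi$ and $J$ is a connected algebraic subgroup of $H\times G$.
\end{prop}
\begin{proof}
Let $(H,W)$ be definable, with $n=\dim W$. We may assume $n>0$. Take an $\cM$-definable $C^1$ immersion $h$ from an open cell $D\subs\R^n$ into a plaque of $(H,W)$. Take an $\cM$-generic $a\in D$ and put $\beta=h(a)$.

For $\chi\in W^\perp$, the form $\beta^*\chi$ is closed and vanishes on the $\partial_i$. So $\beta^*\chi=\sum_lc_l\eta_l$ for some $K$-linearly independent $\Pi$-forms $\eta_l$. Applying $\nabla_i$ gives $\sum_l(\partial_ic_l)\eta_l=0$. Hence the $c_l$ are real, and $\beta^*\chi$ is itself a $\Pi$-form. Doing this for a basis of $W^\perp$, we get a product $(G,V)$ of members of $\Pi$, a point $\gamma\in G(K)$ tangent to $V$, and a linear map $\chi\mapsto\omega_\chi$ from $W^\perp$ to $V^\perp$ such that $\beta^*\chi=\gamma^*\omega_\chi$.

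Let $X\subs H\times G$ be the algebraic locus of $(\beta,\gamma)$ over $\R$. It is geometrically irreducible, since $\R$ is algebraically closed in $K$. The invariant forms $\chi-\omega_\chi$ on $H\times G$ restrict to zero on the smooth part of $X$. For large $N$, the map
\[X^{2N}\to H\times G,\qquad(x_1,\dots,x_{2N})\mapsto x_1-x_2+\dots-x_{2N}\]
is dominant onto the connected algebraic subgroup $J$ generated by $X-X$, which is defined over $\R$. An invariant form pulls back under this map to the alternating sum of its restrictions to the factors. By generic smoothness, each $\chi-\omega_\chi$ therefore vanishes on $\Lie J$. So if $(w,v)\in\Lie J$ and $v\in V$, then $\chi(w)=\omega_\chi(v)=0$ for all $\chi\in W^\perp$. Thus $J[V]\subs W$.

Conversely, write $\gamma=g(a)$. After shrinking $D$, the map $(h,g)$ is $C^1$ with values in $X$, and $g^*\omega=0$ for all $\omega\in V^\perp$. Now $X$ lies in a coset of $J$. So the differential of $(h,g)$ at a real point of $D$, translated to the origin, takes values in $\Lie J\cap(W\times V)$. Its first component maps onto $W$. Thus $W\subs J[V]$.
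\end{proof}

By Proposition~\ref{control} and Lemma~\ref{basic}(ii), we obtain the following.

\begin{cor}\label{Sigma}
For any $\Pi$, the class $\Sigma(\R(\Pi))$ consists of the pairs $(H,J[V])$ with $(G,V)$ a finite product of members of $\Pi$. If $(\Sigma,k)$ is admissible, then $\Sigma(\R(\Sigma)^k)=\Sigma$.
\end{cor}

\subsection*{Subquotients}
The class $\gen\cG$ is closed under products, connected subgroups and quotients. It is also closed under isogeny, since each of two isogenous groups is a quotient of the other.

If $H\in\gen\cG$, then $\exp_H$ is locally definable in $\R_\cG$. This is clear for products and subgroups. For a quotient $\pi:G\to H$ we have $\exp_H=\pi\circ\exp_G\circ\,\sigma$, where $\sigma$ is a linear section of the differential of $\pi$.

Given a pair $(H,W)$, let $H_0$ be the largest and $H_1$ the smallest connected algebraic subgroup of $H$ such that $\Lie H_0\subs W\subs\Lie H_1$. Call $H_1/H_0$ the \emph{core} of the pair. Applying Lemma~\ref{basic}(ii) to the graph of $H_1\to H_1/H_0$ shows that $(H,W)$ and $(H_1/H_0,W/\Lie H_0)$ are definable in the same structures.

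\begin{prop}\label{core}
A pair is definable in $\R_\cG$ if and only if its core is in $\gen\cG$.
\end{prop}
\begin{proof}
If the core is in $\gen\cG$, its exponential map is locally definable, so the pair is definable. Conversely, suppose $(H,W)$ is definable. By Corollary~\ref{Sigma}, $W=J[V]$ for some $J\subs H\times G$ with $G\in\gen\cG$. Let $J_1$ be the projection of $J$ to $H$, let $N=\{h:(h,0)\in J\}$, and let $J_0$ be the identity component of $N$. Then $\Lie J_0\subs W\subs\Lie J_1$, so the core is a subquotient of $J_1/J_0$. This group is isogenous to $J_1/N$, which is a quotient of the projection of $J$ to $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exp theorem}]
One direction was noted above. Suppose $\exp_H$ is locally definable in $\R_\cG$. Then $\Gamma_H$ is definable, so its core $H_1/H_0$ is in $\gen\cG$, where $H_0\subs H_1\subs\Lie H\times H$. Since $\Lie H_0$ lies in the diagonal, the natural map $H_1\to(H_1/H_0)\times\Lie H$ has finite kernel. So $H_1\in\gen\cG$. Since $\Lie H_1$ contains the diagonal, $H_1$ projects onto $H$. So $H\in\gen\cG$.
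\end{proof}

\subsection*{Complex groups}
The exponential map of a complex group $G$ is that of its Weil restriction $\Res G$. Write $\bar G$ for the complex conjugate of $G$.

\begin{cor}\label{complex}
Let $H$ and $G_i$, for $i\in I$, be connected commutative complex algebraic groups. Then $\exp_H$ is locally definable from the restricted maps $\exp_{G_i}$ if and only if $H$ is a subquotient of a finite product of copies of $\ga$, the $G_i$ and the $\bar G_i$.
\end{cor}
\begin{proof}
Weil restriction and complexification preserve products and subquotients. Also $\Res\bar G\cong\Res G$ and $(\Res G)_\C\cong G\times\bar G$. So the stated condition is equivalent to $\Res H\in\gen{\{\Res G_i:i\in I\}}$.
\end{proof}

For abelian varieties, the condition says that each simple factor of $H$ is isogenous to a simple factor of some $G_i$ or $\bar G_i$. A $\wp$-function is locally interdefinable with the exponential map of its elliptic curve \cite[Section~5]{JKS}, so we recover \cite[Theorem~1.1]{JKS}.

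The corollary also detects extensions. Products of a vector group and a semiabelian variety form a class closed under subquotients, and this class does not contain the universal vector extension of an elliptic curve. In suitable birational coordinates, the exponential map of that extension is $(z,w)\mapsto(\wp(z),\wp'(z),w+\zeta(z))$, where $\wp=-\zeta'$. So no restriction of a Weierstrass $\zeta$-function to a disc is definable from the restricted exponential maps of semiabelian varieties.

\section{Descent}

The $\Pi$-forms needed to express $db$ may involve elements of $K$ which cannot be recovered from $b$. We now remove them.

\begin{prop}\label{descent}
Suppose $\Pi$ controls $\cM$ over $\cB$. Let $a$ be an $\cM$-generic $n$-tuple and let $b\in K=\dcl_\cM(a)$. Then there are
\begin{enumerate}[(i)]
\item a $\cB$-generic $m$-tuple $z$, consisting of $a$ and some of the $\partial^\nu b$, with $b\in\dcl_\cB(z)$;
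\item a finite product $G$ of groups occurring in $\Pi$, a point $\gamma\in G(\dcl_\cB(z))$, and invariant forms $\omega_1,\dots,\omega_r$ on $G$,
\end{enumerate}
such that the $\gamma^*\omega_l$ vanish on all the $\partial_i$ and span a $K$-subspace of dimension $m-n$.
\end{prop}
\begin{proof}
For $c\in K$ put $\theta(c)=dc-\sum_i\partial_ic\,da_i$. This vanishes on all the $\partial_i$, and Lemma~\ref{Lie derivative} gives $\nabla_i\theta(c)=\theta(\partial_ic)$. Write
\[\theta(b)=c_1\eta_1+\dots+c_r\eta_r\]
with $\Pi$-forms $\eta_l$ and $r$ minimal. The $\Pi$-forms are an $\R$-vector space, so the $c_l$ are linearly independent over $\R$. Applying the $\nabla_i$ repeatedly, we get $\theta(\partial^\nu b)=\sum_l(\partial^\nu c_l)\eta_l$ for all $\nu$. By Lemma~\ref{Wronskian}, the $\eta_l$ have the same $K$-span $N$ as the $\theta(\partial^\nu b)$.

It follows that the $da_i$ and the $d\partial^\nu b$ together span $N\oplus K\,da_1\oplus\dots\oplus K\,da_n$. Choose $z=(z_1,\dots,z_m)$, consisting of $a$ and some of the $\partial^\nu b$, so that the $dz_j$ form a basis of this space. Then $\dim N=m-n$, and (i) holds by \eqref{dcl span}.

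Extend $z$ to a $\dcl_\cB$-basis of $K$, and write $\eta_l=\sum_{j\le m}p_{lj}\,dz_j$. As $\eta_l$ is closed, $D_sp_{lj}=0$ for every index $s$ outside $\{1,\dots,m\}$. By \eqref{dcl span} again, $p_{lj}=P_{lj}(z)$ for some $\cB$-definable function $P_{lj}$.

Now write $\eta_l=\gamma_0^*\omega_l$ with a single point $\gamma_0\in G(K)$. Then $\gamma_0=F(z,w)$, where $F$ is $\cB$-definable and $w$ is a finite tuple of further basis elements. The identities
\[F^*\omega_l=\sum_{j\le m}P_{lj}(x)\,dx_j\]
in the variables $(x,y)$ hold at the $\cB$-generic point $(z,w)$. So they hold on a $\cB$-definable open cell $C$ containing it, on which $F$ is $C^1$. By definable choice there is a $\cB$-definable map $\sigma$ with $(x,\sigma(x))\in C$ for all $x$ in the projection of $C$. It is $C^1$ on an open cell containing $z$. Pulling the identities back along $x\mapsto(x,\sigma(x))$ leaves their right-hand sides unchanged. Hence $\gamma=F(z,\sigma(z))$ satisfies $\gamma^*\omega_l=\eta_l$ for all $l$.
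\end{proof}

\section{Definable sets}

\subsection*{Behaviour at infinity}
The point $\gamma$ just constructed need not lie in a compact part of $G$, so plaques alone will not capture it. The next two lemmas deal with this. We say that a map \emph{stays near} a linear subspace if its distance from that subspace is bounded.

\begin{lemma}\label{curves}
Let $\cS$ be polynomially bounded, with $k=k(\cS)$. Let $t:D\to(0,\infty)^q$ and $u:D\to\R^p$ be $\cS$-definable, and suppose $(\log t,u)$ stays near a subspace $W\subs\R^q\times\R^p$. Let $W_1$ be the real span of $\{\rho\in k^q:(\rho,0)\in W\}$, and let $W_2=\{v\in\R^p:(0,v)\in W\}$. Then $(\log t,u)$ stays near $W_1\times W_2$.
\end{lemma}
\begin{proof}
The space $W_1$ is cut out by linear forms $\beta$ with coefficients in $k$. The space $W_2$ is cut out by the linear forms $\mu$ such that $(\lambda,\mu)\in W^\perp$ for some $\lambda$. So it suffices to bound the $\cS$-definable functions $t^\beta+t^{-\beta}$ and $|\mu(u)|$, where $t^\beta=\prod_jt_j^{\beta_j}$.

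If one of them is unbounded, it tends to infinity along an $\cS$-definable curve in $D$, with parameter $s\to+\infty$. By Fact~\ref{dichotomy}, along this curve $\log t=\rho\log s+O(1)$ for some $\rho\in k^q$. For each $(\lambda,\mu)\in W^\perp$ we then have
\[\lambda(\rho)\log s+\mu(u)=O(1).\]
But $\mu(u)$ is either bounded or grows like a positive power of $s$. So $\lambda(\rho)=0$ and $\mu(u)$ is bounded along the curve. Hence $(\rho,0)\in W$, so $\rho\in W_1$, and each $t^\beta+t^{-\beta}$ is bounded along the curve too. This is a contradiction.
\end{proof}

\begin{lemma}\label{leaf}
Let $h:D\to G(\R)$ be a $C^1$ map definable in a structure $\cS$, where $D$ is an open cell, and let $a\in D$ be $\cS$-generic. After replacing $D$ by a smaller $\cS$-definable open cell containing $a$, there is a subspace $V\subs\Lie G$ such that:
\begin{enumerate}[(i)]
\item $V^\perp$ consists of the invariant forms $\omega$ with $h^*\omega=0$;
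\item $(G,V)$ is definable in $\cS$;
\item $h(D)$ is contained in a set $E$ which lies in a coset of $\exp_G(V)$ and is definable in $\R(\{(G,V)\})^{k(\cS)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A\cong\gm^q\times\ga^p$ be the product of the maximal split torus and the maximal unipotent subgroup of $G$. By Chevalley's theorem, $G/A$ is an extension of an abelian variety by an anisotropic torus, so $(G/A)(\R)$ is compact. The group $G(\R)/A(\R)$ is an open subgroup of it. So $G(\R)/A^+$ is compact, where $A^+=(0,\infty)^q\times\R^p$.

Take $U$ as in the definition of a plaque. Finitely many translates of $U+A^+$ cover $G(\R)$. By definable choice, after shrinking $D$ we can write $h=g+c+(t,u)$, where $g\in G(\R)$, and $c:D\to U$ and $(t,u):D\to A^+$ are $\cS$-definable and $C^1$. Thus
\[h=g+\exp_G\circ\,\ell,\qquad\text{where}\quad\ell=\log_Gc+(\log t,u):D\to\Lie G.\]
Let $V$ be the span of the images of the differentials $d\ell_x$, for real $x\in D$. Then (i) holds, because $h^*\omega=\omega\circ d\ell$. As $D$ is connected, $\ell(D)$ lies in a coset $v_0+V$.

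For (ii), choose real points $x_i\in D$ and vectors $e_i$ such that the $d\ell_{x_i}(e_i)$ form a basis of $V$. By the inverse function theorem, the map $(s_i)\mapsto\sum_i(\ell(x_i+s_ie_i)-\ell(x_i))$ takes a small cube about $0$ onto a bounded neighbourhood of $0$ in $V$. Its composite with $\exp_G$ is $\sum_i(h(x_i+s_ie_i)-h(x_i))$, which is $\cS$-definable.

For (iii), note that $\log_Gc$ is bounded. So $(\log t,u)$ stays near $V$. It takes values in $\Lie A$, so it stays near $W=V\cap\Lie A$. Put $W'=W$ if $k(\cS)=\infty$, and otherwise put $W'=W_1\times W_2$ as in Lemma~\ref{curves}. In both cases $W'\subs V$, the map $\ell$ stays near $W'$, and $\exp_G(W')$ is definable in $\Rbar^{k(\cS)}$. So $\ell(D)-v_0$ lies in the sum of $W'$ and a bounded subset of $V$. If $\Lambda$ is a plaque of $(G,V)$, we can therefore take
\[E=g+\exp_G(v_0)+\exp_G(W')+\Lambda+\dots+\Lambda\]
with enough copies of $\Lambda$.
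\end{proof}

\subsection*{The classification}
All our remaining results follow from the next theorem.

\begin{theorem}\label{technical}
Suppose $\Pi$ controls $\cM$ over $\cB$, and let $\cB\subs\cS\subs\cM$. Let $\cB'$ be the expansion of $\cB$ by the plaques of all pairs $(G,V)\in\Sigma(\cS)$ such that $G$ is a finite product of groups occurring in $\Pi$. Then $\cS=(\cB')^{k(\cS)}$.
\end{theorem}
\begin{proof}
Put $\cS'=(\cB')^{k(\cS)}$, a reduct of $\cS$. Let $a$ be an $\cM$-generic $n$-tuple and let $b\in\dcl_\cS(a)$. By Lemma~\ref{compactness} it is enough to show that $b\in\dcl_{\cS'}(a)$.

Take $z$, $G$, $\gamma$ and the $\omega_l$ from Proposition~\ref{descent}. Derivatives of $\cS$-definable functions are $\cS$-definable, so $z=\xi(a)$ for an $\cS$-definable map $\xi$. Write $\gamma=F(z)$, where $F$ is a $\cB$-definable $C^1$ map on an open cell $Z\subs\R^m$ containing $z$. We may assume that the $F^*\omega_l$ span a space of dimension $m-n$ at every point of $Z$. On some $\cS$-definable open cell containing $a$, the map $h=F\circ\xi$ is defined and $C^1$, and $h^*\omega_l=0$ for all $l$.

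Apply Lemma~\ref{leaf} to $h$, obtaining $V$ and $E$. By parts (ii) and (iii) of that lemma, $E$ is $\cS'$-definable. So $Y=F^{-1}(E)$ is an $\cS'$-definable set containing $z$. By part (i), $V$ is contained in $V_0=\bigcap_l\ker\omega_l$. So $E$ lies in a coset of $\exp_G(V_0)$, and is covered by countably many translates of a plaque of $(G,V_0)$. By Lemma~\ref{rank}, $Y$ is covered by countably many $C^1$ submanifolds of dimension $n$. Hence $\dim Y\le n$.

Thus $z$ has $\dcl_{\cS'}$-dimension at most $n$. It contains the $\cS'$-generic $n$-tuple $a$, so it lies in $\dcl_{\cS'}(a)$. Since $b\in\dcl_\cB(z)$, so does $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
By Proposition~\ref{control}, the class of all pairs controls $(\Rab,\exp)$ over $\Rbar$. So by Theorem~\ref{technical}, each reduct $\cS$ equals $\R(\Sigma(\cS))^{k(\cS)}$. By Lemma~\ref{basic}, $(\Sigma(\cS),k(\cS))$ is admissible.

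Conversely, let $(\Sigma,k)$ be admissible and put $\cS=\R(\Sigma)^k$. Then $\Sigma(\cS)=\Sigma$ by Corollary~\ref{Sigma}. Also $k(\cS)=k$: this is trivial for $k=\infty$, and otherwise it holds because $\cS\subs\Ran^k$. So the two maps are mutually inverse, and both preserve inclusions.
\end{proof}

If $X$ is definable in $\Rab$, then $\cS=(\Rbar,X)$ equals $\R(\Sigma(\cS))$. A definition of $X$ uses only finitely many of these pairs, so $X$ is interdefinable with a plaque of their product, as claimed in the introduction.

\begin{proof}[Proof of Theorem~\ref{intersection theorem}]
The sets definable in both structures are the definable sets of a reduct $\cS$ of $\Rab$. By Lemma~\ref{basic}(i), $\Sigma(\cS)=\Sigma(\R_{\cG_1})\cap\Sigma(\R_{\cG_2})$. By Proposition~\ref{core}, this is the class of pairs with core in $\cG_0=\gen{\cG_1}\cap\gen{\cG_2}$. As $\gen{\cG_0}=\cG_0$, it equals $\Sigma(\R_{\cG_0})$. Both $\cS$ and $\R_{\cG_0}$ have field of exponents $\Q$, so they are equal by Theorem~\ref{classification}.
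\end{proof}

In the notation of \cite{JKS}, $\R_{\PR(\cF)}$ is the smallest structure in which the functions in $\cF$ are locally definable. The following contains Theorems~1.2 and~7.2 of that paper.

\begin{cor}
Let $\cF_1$ and $\cF_2$ be sets of $\wp$-functions, each possibly together with complex exponentiation. Let $\cF_0$ consist of those members of $\cF_1$ which belong to $\cF_2$, or come from a member of $\cF_2$ by isogeny and Schwarz reflection. A set is definable both in $\R_{\PR(\cF_1)}$ and in $\R_{\PR(\cF_2)}$ if and only if it is definable in $\R_{\PR(\cF_0)}$.
\end{cor}
\begin{proof}
Let $\cG_i$ be the set of Weil restrictions of the complex groups attached to $\cF_i$. We need $\gen{\cG_1}\cap\gen{\cG_2}=\gen{\cG_0}$, and the inclusion from right to left is clear. Tori and abelian varieties are semisimple up to isogeny. So a member of the intersection is isogenous to a product of copies of $\ga$ and of simple groups $A$, each of which is a subquotient both of some $\Res E_1\in\cG_1$ and of some $\Res E_2\in\cG_2$. Complexifying $A$ shows that $E_1$ is isogenous to $E_2$ or to $\bar E_2$. So $\Res E_1\in\cG_0$, and $A\in\gen{\cG_0}$.
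\end{proof}

\section{Applications to real exponentiation}

\begin{proof}[Proof of Corollary~\ref{Rexp cor}]
We have $\R_{\{\gm\}}=(\Rbar,\exp|_{[0,1]})$ and $\Rexp=\R(\Sigma_0)^\infty$, where $\Sigma_0=\Sigma(\R_{\{\gm\}})$. For a subfield $k'\subs\R$, let $\Sigma_{k'}$ be the smallest closed class containing the $P_\alpha$ with $\alpha\in k'$. By Theorem~\ref{classification}, it suffices to prove that every closed class $\Sigma\subsetneq\Sigma_0$ is some $\Sigma_{k'}$, and that $\Sigma_{k'}$ contains neither $\Gamma_{\gm}$ nor any $P_\beta$ with $\beta\notin k'$.

By passing to its core, we may take a member of $\Sigma$ to be $(\ga^p\times\gm^q,W)$. The space $W$ is the graph of a linear map from some of the coordinates to the others, with matrix $(\alpha_{ij})$ say. So near the identity a plaque is the graph of the map
\[y_j=\epsilon_j\Bigl(\sum_i\alpha_{ij}\,\epsilon_i^{-1}(x_i)\Bigr),\]
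where each $\epsilon$ is the identity or $\exp$, according to the type of the coordinate. This map is interdefinable with the germs $\epsilon_j(\alpha_{ij}\epsilon_i^{-1}(x))$: use the group law in one direction, and set all but one variable equal to the identity in the other. Each germ is semialgebraic, or is a restricted power function, or is interdefinable with $\exp|_{[0,1]}$. The last case would give $\Sigma=\Sigma_0$. So $\Sigma$ is generated by the $P_\alpha$ which it contains. Their exponents form a field $k'$, as one sees by multiplying, dividing, composing and inverting power functions. Thus $\Sigma=\Sigma_{k'}$.

By Corollary~\ref{Sigma}, a member of $\Sigma_{k'}$ is $(H,J[V])$, with $J\subs H\times\gm^N$ and $V$ defined over $k'$. If $H=\gm^2$, then $\Lie J$ is defined over $\Q$, so $J[V]$ is defined over $k'$. Thus $P_\beta\in\Sigma_{k'}$ implies $\beta\in k'$, as Bianconi showed in \cite{Bia05}. If $H=\ga\times\gm$, then $J$ is the product of a subgroup of $\ga$ and a torus. So $J[V]$ is a product of two subspaces, and is not the diagonal.
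\end{proof}

For example, $(\Rbar,x^{\sqrt2}|_{[1,2]})$ is a minimal proper expansion of the real field. Each of its definable sets is either semialgebraic or defines all the others.

\begin{proof}[Proof of Theorem~\ref{vdDM}]
Let $\cB\subs\cS\subs(\cB,\exp)$. By Proposition~\ref{control}(ii), Theorem~\ref{technical} applies with $\Pi=\{\Gamma_{\gm}\}$. The groups which occur are powers of $\ga\times\gm$. Every pair on such a group is already definable in $\cB$, because $\exp|_{[0,1]}$ is. So $\cB'=\cB$ and $\cS=\cB^{k(\cS)}$. For the last statement take $\cB=\Ran$, and note that $k(\cS)$ is $\R$ or $\infty$ when $\cS$ expands $\Ran^{\R}$.
\end{proof}

Finally, take $\cB=(\Rbar,\exp|_{[0,1]})$. The theorem shows that every subset of $\R^n$ definable both in $\Ran$ and in $\Rexp$ is definable from the restricted exponential function. For functions of one variable this was proved in \cite{JLG}.

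\end{document}
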